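\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\UT}{UT}
\renewcommand{\epsilon}{\varepsilon}

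\title[Amenability and finitely presented Grothendieck pairs]{Amenability is not a profinite property of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented, residually finite, elementary amenable group $A$ which lies in infinitely many pairwise non-isomorphic finitely presented, residually finite, non-amenable groups, in such a way that each inclusion induces an isomorphism of profinite completions. We also construct a $2$-generator residually finite amenable group which lies in the same way in uncountably many $2$-generator groups with Kazhdan's property (T). These results answer two questions of Kionke and Schesler.
\end{abstract}
\maketitle

\section{Introduction}

A residually finite group $G$ is a dense subgroup of its profinite completion $\widehat{G}$, and one would like to know how much of $G$ this compact group remembers. A demanding test is provided by \emph{Grothendieck pairs}. These are proper inclusions $A<G$ of finitely generated, residually finite groups for which $\widehat{A}\to\widehat{G}$ is an isomorphism. Grothendieck \cite{Gro} asked whether there are such pairs of finitely presented groups. Platonov and Tavgen \cite{PT} found finitely generated pairs, and Bridson and Grunewald \cite{BG} found finitely presented ones.

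Kionke and Schesler \cite{KS1} showed that amenability need not pass from $A$ to $G$. They built a $6$-generator amenable branch group which forms a Grothendieck pair with uncountably many $18$-generator groups containing non-abelian free subgroups. In the introduction of \cite{KS1} they raised the following problem.

\smallskip
$(*)$ \textit{Is there a Grothendieck pair $A<G$ of finitely presented groups in which $A$ is amenable and $G$ is not?}
\smallskip

Our main result, stated in explicit form in Theorem~\ref{thm:precise}, says that there is.

\begin{theorem}\label{thm:main}
There are a finitely presented, residually finite group $A$ and infinitely many pairwise non-isomorphic finitely presented, residually finite groups $G_n\geq A$ with the following properties:
\begin{enumerate}
\item the inclusion induces an isomorphism $\widehat{A}\to\widehat{G_n}$,
\item $A$ is (locally finite)-by-$\Z^{13}$, and hence elementary amenable,
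\item $G_n$ contains $\SL_{16}(\F_{17}[y])$, and hence a non-abelian free group.
\end{enumerate}
\end{theorem}

There are only countably many finitely presented groups, so the family is as large as it can be. As observed in \cite{KS1}, the fibre products of \cite{PT,BG} cannot give such examples. The recent small cancellation construction of Fournier-Facio \cite{FF} recovers the result of \cite{KS1} on free subgroups, but not the one on amenability.

Our groups are Steinberg groups, extended by $\Z^{13}$. The ring underlying $A$ is the group algebra $R_0$ of a locally finite unitriangular group. To obtain $G_n$ we adjoin to $R_0$ a solution of a recursion $y_j=\alpha_j+\beta_jy_{j+n}$. In each finite quotient of $R_0$ the long products $\beta_j\beta_{j+n}\cdots$ vanish. So the recursion has exactly one solution there, and the finite quotients do not change. In $R_0$ itself these products are non-zero, and the $y_j$ turn out to be transcendental. The finite presentations combine a trick of Baumslag \cite{Bau} with the idea behind the groups of Abels \cite{Abe}; see \cite{San} for those groups over general rings. Steinberg groups over finitely presented rings were shown to be finitely presented by Krsti\'c and McCool \cite{KM}, and we need an equivariant analogue of their theorem. Steinberg groups also supply the finitely presented, residually finite torsion groups of \cite{OAI}.

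\smallskip

One may also ask how far from amenable $G$ can be. Aka \cite{Aka} proved that property (T) is not a profinite property, using arithmetic groups. Kionke and Schesler \cite[Theorem~10.2]{KS2} found a Grothendieck pair consisting of an amenable group and a group with property $(\tau)$, and asked whether $(\tau)$ can be replaced by (T) \cite[Question~10.4]{KS2}. It can, and with the least possible number of generators.

\begin{theorem}\label{thm:kazhdan}
There is an infinite, residually finite, amenable $2$-generator group $A$ with the following property. Every countable residually finite group embeds in a residually finite $2$-generator group $G\geq A$ with property \textup{(T)} such that the inclusion induces an isomorphism $\widehat{A}\to\widehat{G}$. In particular, there are uncountably many pairwise non-isomorphic such groups $G$.
\end{theorem}

We have not been able to achieve both improvements in a single pair. The groups in Theorem~\ref{thm:main} map onto $\Z$, and the proof of Theorem~\ref{thm:kazhdan} gives no finite presentations. So the following remains open.

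\begin{question}
Is there a Grothendieck pair $A<G$ of finitely presented groups in which $A$ is amenable and $G$ has property \textup{(T)}?
\end{question}

Section~\ref{sec:kazhdan} fixes notation and proves Theorem~\ref{thm:kazhdan}. The other sections are devoted to Theorem~\ref{thm:main}. Section~\ref{sec:presentations} contains the tools for finite presentability. In Section~\ref{sec:construction} we define $A$ and $G_n$ and show that they are finitely presented. In Section~\ref{sec:finite} we compare their finite quotients and prove that the underlying rings are residually finite. To carry this over to the groups we show in Section~\ref{sec:K2} that an unstable $K_2$ vanishes, using a theorem of Waldhausen \cite{Wal}. In Section~\ref{sec:infinitely} the groups $G_n$ are told apart by an entropy invariant.

\section{Amenable subgroups of Kazhdan groups}\label{sec:kazhdan}

\subsection{Elementary groups and Steinberg groups}
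Rings are associative and unital. We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. For a ring $S$ and $N\geq3$, let $\E_N(S)$ be the group generated by the elementary matrices $e_{ij}(a)=1+aE_{ij}$, where $i\neq j$ and $a\in S$. The \emph{Steinberg group} $\St_N(S)$ has generators $x_{ij}(a)$ and relations
\begin{align}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\tag{S1}\\
[x_{ij}(a),x_{pq}(b)]&=1&&\text{if }j\neq p\text{ and }i\neq q,\tag{S2}\\
[x_{ij}(a),x_{jq}(b)]&=x_{iq}(ab)&&\text{if }i\neq q.\tag{S3}
\end{align}
Once (S1) and (S2) are known, it suffices to check (S3) on additive generators of $S$. The kernel of $\St_N(S)\to\E_N(S)$ is denoted by $K_2(N,S)$, and $K_2(S)=\varinjlim_N K_2(N,S)$. All these functors commute with direct limits of rings. By Whitehead's lemma, $\E_N(S)$ contains $\diag(u,u^{-1},1,\dots,1)$ for every unit $u$, and so it contains all diagonal matrices with entries in $[S^\times,S^\times]$.

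\begin{lemma}\label{lem:level}
Let $\pi$ be a homomorphism from $\St_N(S)$ to a finite group. Then
$J=\{a\in S\mid \pi(x_{ij}(a))=1\text{ for all }i\neq j\}$
is a two-sided ideal of finite index, and $\pi$ factors through $\St_N(S/J)$.
\end{lemma}
\begin{proof}
By (S1), $J$ is a finite intersection of additive subgroups of finite index. It is an ideal by (S3). Adding the relations $x_{ij}(J)=1$ to $\St_N(S)$ gives $\St_N(S/J)$.
\end{proof}

\subsection{Subgroups of a product of finite simple groups}
Let $\Sigma$ be an infinite, finitely generated, simple, amenable group which is locally embeddable into finite groups. The commutator subgroup of the topological full group of an infinite minimal subshift has these properties \cite{Mat,JM,GM}. Write $\Sigma$ as a quotient of a finitely generated free group $W$. Local embeddability provides finite quotients $F_m$ of $W$ such that, for each $w\in W$ and all sufficiently large $m$, the word $w$ is trivial in $F_m$ if and only if it is trivial in $\Sigma$. We may assume that $1<|F_1|<|F_2|<\cdots$. Put
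\[
\cM=\prod_m\End_{\F_2}(\F_2[F_m]),\qquad \Pi=\GL_3(\cM)=\prod_m\SL_{3|F_m|}(\F_2),
\]
and let $\cI\subseteq\cM$ and $\Pi_0\leq\Pi$ be the corresponding direct sums. The factors of $\Pi$ are pairwise non-isomorphic non-abelian simple groups.

The groups we construct are frames in $\Pi$ in the sense of Kassabov and Nikolov \cite{KN}. The use of elementary groups over finitely generated rings of matrices of unbounded size goes back to Kassabov \cite{Kas}.

\begin{lemma}\label{lem:frame}
If $\Pi_0\leq K\leq\Pi$ and $K/\Pi_0$ has no non-trivial finite quotient, then $\widehat{K}\to\Pi$ is an isomorphism.
\end{lemma}
\begin{proof}
A homomorphism from $K$ to a finite group kills all simple factors beyond some index $m$. Modulo the direct sum of these factors, $K$ is the direct product of the first $m$ factors with $K/\Pi_0$. So the homomorphism factors through the projection onto the first $m$ factors.
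\end{proof}

Let $\lambda\colon W\to\cM^\times$ be given by left translation. Let $e\in\cM$ be, in each coordinate, the projection onto the basis vector $1\in F_m$ which kills the other basis vectors. Let $A_1\leq\Pi$ be generated by the six matrices $e_{ij}(e)$ and the diagonal matrices with entries in $\lambda(W)$. This group is finitely generated.

\begin{lemma}\label{lem:A1}
The group $A_1$ is amenable and contains $\Pi_0$, and $\widehat{A_1}=\Pi$.
\end{lemma}
\begin{proof}
The group $A_1$ contains the matrices $e_{ij}(\lambda(v)e\lambda(w)^{-1})$ for all $v,w\in W$. In each coordinate the elements $\lambda(v)e\lambda(w)^{-1}$ run through all matrix units. So $A_1$ projects onto every factor of $\Pi$, and hence onto every finite subproduct. Since $F_m$ is not a quotient of $\Sigma$, some $w\in W$ is trivial in $\Sigma$ but not in $F_m$. Then $\diag(\lambda(w),1,1)$ lies in a finite subproduct and has non-trivial $m$-th coordinate, so its normal closure in $A_1$ contains the $m$-th factor. Thus $\Pi_0\leq A_1$.

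Modulo $\cI$, the map $\lambda$ factors through $\Sigma$, and the $\lambda(v)e\lambda(w)^{-1}$ form a system of non-zero matrix units indexed by $\Sigma$. Hence the matrices above generate a normal subgroup of $A_1/\Pi_0$ isomorphic to $\varinjlim_d\SL_d(\F_2)$, which is infinite, simple and locally finite. The quotient by this subgroup is a quotient of $\Sigma^3$. It follows that $A_1$ is amenable and that Lemma~\ref{lem:frame} applies.
\end{proof}

\begin{proposition}\label{prop:T}
There is a number $r$ such that every countable residually finite group $\Delta$ embeds in an $r$-generator group $K$ with property \textup{(T)} which satisfies $A_1\leq K\leq\Pi$ and $\widehat{K}=\Pi$.
\end{proposition}
\begin{proof}
Every countable residually finite group embeds in a residually finite $2$-generator group \cite{Wil}, so we may assume that $\Delta$ has two generators. Since $|F_m|\to\infty$, we can embed $\Delta$ in $\prod_m\Alt(F_m)\leq\cM^\times$. Every even permutation is a commutator of two permutations \cite{Ore}. So the generators of $\Delta$ are $[c_1,c_2]$ and $[c_3,c_4]$ for some $c_i\in\cM^\times$.

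Fix $w\in W$ which is non-trivial in $\Sigma$. For large $m$, the $m$-th coordinate of $\lambda(w)$ is a permutation without fixed points, so the $m$-th coordinate of $\lambda(w)-1$ has rank at least $|F_m|/2$. Hence there are $a,b,a',b'\in\cM$ with
\begin{equation}\label{eq:rank}
a(\lambda(w)-1)b+a'(\lambda(w)-1)b'\equiv1\pmod{\cI}.
\end{equation}
Let $S\subseteq\cM$ be the ring generated by $\lambda(W)$, $e$, $a,b,a',b'$ and the $c_i^{\pm1}$, and put $K=\E_3(S)$. The number of generators of $S$, and so of $K$, is bounded independently of $\Delta$. By the theorem of Ershov and Jaikin-Zapirain \cite{EJ}, the group $\E_3$ of a finitely generated ring has property (T).

From $\Pi_0\leq A_1\leq\GL_3(S)$ we get $\cI\subseteq S$, and so $\Pi_0\leq K$. Whitehead's lemma shows that $\Delta$ embeds in $K$. It also gives $A_1\leq K$, because $\Sigma$ is perfect and $\Pi_0\leq K$. In a finite quotient ring of $S/\cI$ the infinite simple group $\Sigma$ has trivial image, so this ring is zero by \eqref{eq:rank}. By Lemma~\ref{lem:level} the group $K/\Pi_0\cong\E_3(S/\cI)$ has no non-trivial finite quotient. Now apply Lemma~\ref{lem:frame}.
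\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kazhdan}]
We reduce the number of generators by the method of \cite{NN}. Increase $r$ so that $A_1$ is $r$-generated too, and let $C_q$ be cyclic of order $q=2^{r+2}$. Put $A=A_1\wr C_q$ and $G=K\wr C_q$. Then $A$ is amenable, $G$ has property (T), and both have profinite completion $\Pi\wr C_q$.

The groups $A_1$ and $K$ are perfect, being finitely generated without non-trivial finite abelian quotients. Let $\Gamma=\langle g_1,\dots,g_r\rangle$ be one of them. Define $f\colon\Z/q\Z\to\Gamma$ by $f(2^i)=g_i$ for $1\leq i\leq r$ and $f=1$ elsewhere, and let $f_i$ be the translate $x\mapsto f(x+2^i)$. For $i\neq j$ the supports of $f_i$ and $f_j$ meet at most in $0$, so $[f_i,f_j]$ is the element $[g_i,g_j]$ of the copy of $\Gamma$ at $0$. Conjugating by the $f_i$, we see that $\langle f,C_q\rangle$ contains the normal closure of these commutators in that copy, which is $[\Gamma,\Gamma]=\Gamma$. Hence $\Gamma\wr C_q$ has two generators.

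Finally, there are uncountably many finitely generated residually finite groups up to isomorphism \cite{Neu}, and each $G$ contains only countably many of them.
\end{proof}

\section{Equivariant presentations}\label{sec:presentations}

\subsection{Eliminating roots}
Let $I$ be a finite set with a preorder $\preceq$ and an equivalence relation $\sim$. We need two cases:
\begin{itemize}
\item[(a)] $I=\{1,\dots,9\}$ with its usual order, where $\{1,5,9\}$ is one equivalence class and all other classes are singletons;
\item[(b)] $i\preceq j$ holds for all $i,j\in I$, and there are at least four equivalence classes.
\end{itemize}
A \emph{root} is a pair $(i,j)$ with $i\neq j$ and $i\preceq j$. Let $\St(I,S)$ be the group with generators $x_{ij}(a)$, for roots $(i,j)$ and $a\in S$, and relations (S1)--(S3). In case (a) this is the upper unitriangular group $\UT_9(S)$, as one sees by collecting a word into an ordered product. In case (b) it is $\St_{|I|}(S)$.

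A root $(i,j)$ is \emph{inner} if $i\sim j$, and \emph{outer} otherwise. Two outer roots $(i,j)$ and $(p,q)$ are \emph{opposite} if $j\sim p$ and $i\sim q$. The next lemma is a form of root elimination, a standard technique for Steinberg groups; compare \cite{Vor}.

\begin{lemma}\label{lem:elimination}
In both cases $\St(I,S)$ is presented by the generators belonging to outer roots, subject to \textup{(S1)} and to those relations \textup{(S2)}, \textup{(S3)} whose left hand side involves two non-opposite outer roots.
\end{lemma}
\begin{proof}
We work in the group with the smaller presentation, define the missing generators, and verify the missing relations. We use the following identity. If $[x,z]=1$, and if $[y,z]$ commutes with both $z$ and $[x,y]$, then
\begin{equation}\label{eq:HW}
[x,[y,z]]=[[x,y],z].
\end{equation}
Indeed, ${}^x[y,z]=[[x,y]y,z]=[y,z]\cdot[[x,y],z]$, and the last two factors commute.

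A \emph{bridge} for an inner root $(i,j)$ is an index $l\not\sim i$ with $i\preceq l\preceq j$. Every inner root has three pairwise inequivalent bridges. For inequivalent bridges $l\preceq l'$ we apply \eqref{eq:HW} to $x_{il}(a)$, $x_{ll'}(b)$, $x_{l'j}(c)$ and get
\[
[x_{il}(a),x_{lj}(bc)]=[x_{il'}(ab),x_{l'j}(c)].
\]
The case $b=1$ shows that $[x_{il}(a),x_{lj}(c)]$ does not depend on the bridge $l$. The case $c=1$ then shows that it depends only on the product of its arguments. We call it $x_{ij}(ac)$. Now (S3) holds whenever both roots on the left are outer.

Consider (S2). If $(i,j)$ is inner and $(p,q)$ is outer, write $x_{ij}(a)$ using a bridge $l\not\sim p,q$. Then $x_{pq}(b)$ commutes with both entries of the commutator. If both roots are inner, write $x_{pq}(b)$ using a bridge $l\not\sim i$ and apply the previous case. Opposite roots occur in (S2) only in case (b). There we write $x_{ij}(a)=[x_{il}(a),x_{lj}(1)]$ with $l$ in a third class, and again $x_{pq}(b)$ commutes with both entries.

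Next consider (S3). If $(i,j)$ is inner and $(j,q)$ is outer, choose a bridge $l\not\sim q$ for $(i,j)$ and apply \eqref{eq:HW} to $x_{il}(1)$, $x_{lj}(a)$, $x_{jq}(b)$. If $(j,q)$ is inner, choose a bridge $l\not\sim i$ for it and apply \eqref{eq:HW} to $x_{ij}(a)$, $x_{jl}(b)$, $x_{lq}(1)$. Finally, (S1) for an inner root follows by expanding $[x_{il}(b)x_{il}(a),x_{lj}(1)]$ and using (S2).
\end{proof}

\begin{corollary}\label{cor:morita}
For $N\geq4$ there are isomorphisms $\St_N(M_m(S))\cong\St_{Nm}(S)$ and $\St_N(S\times S')\cong\St_N(S)\times\St_N(S')$, compatible with the maps to the elementary groups.
\end{corollary}
\begin{proof}
Divide $\{1,\dots,Nm\}$ into $N$ classes of size $m$. Writing each $m\times m$ matrix as a sum of matrices with one entry turns the defining presentation of $\St_N(M_m(S))$ into the presentation in Lemma~\ref{lem:elimination}.

For the second isomorphism we must show that $x_{ij}(a,0)$ commutes with every $x_{pq}(0,b)$. This is a defining relation unless $(p,q)=(j,i)$. That case follows from the others by writing $x_{ji}(0,b)=[x_{jl}(0,b),x_{li}(0,1)]$.
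\end{proof}

\subsection{A unitriangular group}
From now on we put
\[
\cO=\F_2[t,t^{-1},(1+t)^{-1}],\qquad U=\cO^\times=\langle t,1+t\rangle\cong\Z^2,\qquad P=\UT_9(\cO).
\]
The ring $\cO$ is additively generated by $U$. Its non-zero ideals have finite index and intersect in zero. The group $P$ is locally finite of exponent dividing $16$. It is normalized by
\[
D=\{\diag(d_1,\dots,d_9)\mid d_i\in U,\ d_1=d_5=d_9=1\}\cong\Z^{12}.
\]

A group or ring with an action of $D$ is \emph{$D$-finitely presented} if it is the quotient of the free group or ring on finitely many free $D$-orbits by finitely many $D$-orbits of relations. If $\Gamma$ is such a group, then $\Gamma\rtimes D$ is finitely presented.

In the rest of this subsection roots refer to case (a). For an outer root $(i,j)$, let $\cO_{ij}$ be the additive group $\cO$, on which $D$ acts through the \emph{weight} $d\mapsto d_i/d_j$. This weight maps $D$ onto $U$. Two non-opposite outer roots either have the same weight or are \emph{independent}, which means that their weights together map $D$ onto $U\times U$. The next lemma is Baumslag's trick \cite{Bau}.

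\begin{lemma}\label{lem:baumslag}
Let $(i,j)$ and $(p,q)$ be non-opposite outer roots.
\begin{enumerate}
\item The group $\cO_{ij}$ is $D$-finitely presented.
\item Let $\rho\colon\cO_{ij}\to\Gamma$ and $\sigma\colon\cO_{pq}\to\Gamma$ be $D$-equivariant homomorphisms. If $\rho(1)$ commutes with $\sigma(t^{-1})$, $\sigma(1)$ and $\sigma(t)$, then the images of $\rho$ and $\sigma$ commute.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho,\sigma$ be any maps from $U$ to a group such that $\rho(u)\rho(tu)=\rho((1+t)u)$ and $\sigma(u)\sigma(tu)=\sigma((1+t)u)$ for all $u$. Suppose that $\rho(u)$ commutes with $\sigma(t^lu)$ for all $u\in U$ and $|l|\leq m$, where $m\geq1$. Then $\rho(u)\rho(tu)$ commutes with $\sigma(t^mu)\sigma(t^{m+1}u)$. The element $\rho(tu)$ commutes with both factors of the latter product, and $\rho(u)$ commutes with the first. Hence $\rho(u)$ commutes with $\sigma(t^{m+1}u)$. By symmetry and induction, $\rho(u)$ commutes with $\sigma(t^lu)$ for all $l\in\Z$. Given $u,u'\in U$, let $v$ be a sufficiently negative power of $1+t$. Then $\rho(u)$ is a product of elements $\rho(t^lv)$, and $\sigma(u')$ is a product of elements $\sigma(t^lv)$. So $\rho(U)$ commutes with $\sigma(U)$.

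This proves (2) for equal weights. For independent roots, the $D$-translates of the relation $[\rho(1),\sigma(1)]=1$ already say that $\rho(U)$ commutes with $\sigma(U)$.

For (1), consider the group with generators $\rho(u)$, $u\in U$, and relations $\rho(u)^2=1$ and $\rho(u)\rho(tu)=\rho((1+t)u)$. It is $D$-finitely presented, because the kernel of the weight is finitely generated. The relations imply that $\rho(u)$ commutes with $\rho(tu)$. By the first paragraph the group is abelian, so it equals $\F_2[t^{\pm1},s^{\pm1}]/(1+t+s)=\cO$.
\end{proof}

\begin{definition}
A $D$-finitely presented group is \emph{tame} if it is generated by finitely many $D$-fixed elements and finitely many equivariant images of the groups $\cO_{i,i+1}$, $1\leq i\leq8$.
\end{definition}

\begin{lemma}\label{lem:tame}
The group $P$ is tame. Free products and direct products of two tame groups are tame.
\end{lemma}
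\begin{proof}
We use the presentation of $P$ from Lemma~\ref{lem:elimination}. By Lemma~\ref{lem:baumslag}, its relations (S1) and (S2) follow from finitely many orbits of relations. In each of its relations (S3) the two roots on the left are independent. So the case $a=b=1$ yields the relation for all $a,b\in U$, and hence for all $a,b\in\cO$. As $P$ is generated by the subgroups $e_{i,i+1}(\cO)$, it is tame.

The statement on free products is clear. No two of the roots $(i,i+1)$ are opposite. Also, a $D$-fixed element which commutes with $\rho(1)$ commutes with the whole image of an equivariant homomorphism $\rho$ defined on $\cO_{i,i+1}$. So by Lemma~\ref{lem:baumslag}, finitely many orbits of relations turn the free product into the direct product.
\end{proof}

\subsection{Steinberg groups of rings with a $D$-action}

\begin{proposition}\label{prop:St-fp}
Let $S$ be a $D$-finitely presented ring. Suppose that there are a tame group $\Gamma$ and a $D$-equivariant homomorphism $\delta\colon\Gamma\to\St_4(S)$ such that the image of $\Gamma$ in $\E_4(S)$ generates the ring $M_4(S)$. Then $\St_{16}(S)\rtimes D$ is finitely presented.
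\end{proposition}
\begin{proof}
The ring $M=M_4(S)$ is $D$-finitely presented, and $\Z[\Gamma]$ is generated by finitely many $D$-orbits. So the kernel of the surjection $\Z[\Gamma]\to M$ is generated as an ideal by the orbits of a finite set $J_0$. The group $\Lambda=\Gamma^4\rtimes D$ is finitely presented by Lemma~\ref{lem:tame}. It acts on $\St_4(M)$, with $\gamma\in\Gamma^4$ sending $x_{ij}(a)$ to $x_{ij}(\gamma_ia\gamma_j^{-1})$. We first give a finite presentation of $\St_4(M)\rtimes\Lambda$.

Adjoin to $\Lambda$ generators $u_{ij}$, standing for $x_{ij}(1)$. Require that $u_{ij}$ commutes with the finitely generated group $\{\gamma\in\Gamma^4\mid\gamma_i=\gamma_j\}\rtimes D$. Then $\gamma u_{ij}\gamma^{-1}$ depends only on $g=\gamma_i\gamma_j^{-1}$, and we call it $u_{ij}(g)$. Next impose on the $u_{ij}$ the relations (S2) and (S3) with $a=b=1$. Conjugation by $\Gamma^4$ gives these relations for all $a,b\in\Gamma$, except for (S2) with $(p,q)=(i,j)$. That case follows from $u_{ij}(b)=[u_{il}(b),u_{lj}(1)]$. Therefore $g\mapsto u_{ij}(g)$ extends additively to $\Z[\Gamma]$, and (S1)--(S3) hold over $\Z[\Gamma]$. Finally impose $u_{ij}(a)=1$ for $a\in J_0$ and all $i\neq j$. The elements $a\in\Z[\Gamma]$ for which all $u_{ij}(a)$ are trivial form a $D$-invariant ideal, so the maps $u_{ij}$ factor through $M$. They transform correctly under $\Lambda$. Hence we have presented $\St_4(M)\rtimes\Lambda$.

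Identify $\St_4(M)$ with $\St_{16}(S)$ by Corollary~\ref{cor:morita}. The four diagonal blocks give homomorphisms $\St_4(S)\to\St_{16}(S)$ with commuting images. Together with $\delta$ they define an equivariant homomorphism $\delta'\colon\Gamma^4\to\St_{16}(S)$. By (S2) and (S3), an element of the $p$-th block with matrix $g$ conjugates $x_{pq}(a)$ to $x_{pq}(ga)$ and $x_{qp}(a)$ to $x_{qp}(ag^{-1})$, and it centralizes the other generators of $\St_4(M)$. So $\gamma\in\Gamma^4$ acts as conjugation by $\delta'(\gamma)$. Thus $(x,\gamma,d)\mapsto(x\delta'(\gamma),d)$ is a retraction of $\St_{16}(S)\rtimes\Lambda$ onto $\St_{16}(S)\rtimes D$. A retract of a finitely presented group is finitely presented.
\end{proof}

\section{The construction}\label{sec:construction}

Put
\[
k=\F_{17},\qquad B=P^4,\qquad H=B\times P,\qquad R_0=k[H].
\]
When $P$ is regarded as a subgroup of $H$, we mean the last factor. Let $\phi=\diag(t,1,\dots,1,t^{-1})$. The group $Q=D\times\langle\phi\rangle\cong\Z^{13}$ acts on $H$ by simultaneous conjugation in all five factors, and hence it acts on $R_0$.

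The field $k$ has odd characteristic and contains the $16$-th roots of unity. So the group algebra over $k$ of any finite subgroup or finite quotient of $H$ is a product of full matrix algebras over $k$. By a theorem of Steinberg, $K_2(N,k)=1$ for all $N\geq4$; see \cite[\S9]{Mil}. Corollary~\ref{cor:morita} now gives
\begin{equation}\label{eq:K2R0}
K_2(N,R_0)=1\qquad\text{for all }N\geq4.
\end{equation}

For $j\in\Z$ and $1\leq s\leq4$, let $z_{s,j}$ be the matrix $e_{19}(t^{2j})$ in the $s$-th factor of $B$. These elements form a basis of a central elementary abelian $2$-subgroup of $H$. We obtain central idempotents $\epsilon_{s,j}=(1-z_{s,j})/2$ of $R_0$. In the last factor we take $g_j=e_{15}(t^j)$ and $h_j=e_{59}(t^j)$. Define
\[
\alpha_j=\epsilon_{2,j},\qquad
\beta_j=\epsilon_{1,j}\,(1-\epsilon_{3,j}+\epsilon_{3,j}g_j)\,(1-\epsilon_{4,j}+\epsilon_{4,j}h_j).
\]
All these elements are fixed by $D$, and $\phi$ raises the index $j$ by one.

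Let $C$ be the centralizer of $e_{15}(\cO)\cup e_{59}(\cO)$ in $P$. It consists of the matrices whose fifth row and fifth column are those of the identity. So $C$ is $Q$-invariant and has infinite index in $P$. It is generated by the root subgroups of the outer roots $(1,2)$, $(2,3)$, $(3,4)$, $(4,6)$, $(6,7)$, $(7,8)$, $(8,9)$, and hence by finitely many $D$-orbits. The elements $\alpha_j$ and $\beta_j$ commute with $B\times C$.

\begin{definition}
Let $n\in\{1,2,4,8,\dots\}$. The ring $R_n$ is obtained from $R_0$ by adjoining elements $y_j$, $j\in\Z$, subject to the relations
\begin{equation}\label{eq:recursion}
y_jc=cy_j\quad(c\in B\times C),\qquad y_j=\alpha_j+\beta_jy_{j+n}.
\end{equation}
The action of $Q$ extends to $R_n$, with $D$ fixing every $y_j$ and $\phi(y_j)=y_{j+1}$. We put
\[
A=\St_{16}(R_0)\rtimes Q,\qquad G_n=\St_{16}(R_n)\rtimes Q.
\]
\end{definition}

From now on $n$ is a power of $2$. It is useful to describe $R_n$ as a direct limit. Let $T$ be obtained from $k[P]$ by adjoining elements $y_0,\dots,y_{n-1}$ which commute with $C$. Then $T$ is the skew group ring $k\langle Y\rangle\rtimes P$ of the free algebra on the $P$-set
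\[
Y=\{{}^py_i\mid pC\in P/C,\ 0\leq i<n\}.
\]
After a choice of representatives for $P/C$, the \emph{monomials}
\begin{equation}\label{eq:monomial}
{}^{p_1}y_{i_1}\cdots{}^{p_d}y_{i_d}\cdot p\qquad(d\geq0,\ p\in P,\ p_1,\dots,p_d\text{ representatives})
\end{equation}
form a basis of $T$. Let $S_n=k[B]\otimes_kT$, and let $\iota\colon S_n\to R_n$ be the obvious homomorphism. Define a $D$-equivariant endomorphism $\theta$ of $S_n$ by
\[
\theta|_{R_0}=\phi^{-1},\qquad\theta(y_0)=\alpha_{-1}+\beta_{-1}y_{n-1},\qquad\theta(y_i)=y_{i-1}\quad(0<i<n).
\]
It satisfies $\iota\theta=\phi^{-1}\iota$.

\begin{lemma}\label{lem:limit}
The maps $\phi^l\iota$, $l\geq0$, identify the direct limit of $S_n\xrightarrow{\theta}S_n\xrightarrow{\theta}\cdots$ with $R_n$.
\end{lemma}
\begin{proof}
Adjoin to $R_0$ only the $y_j$ with $j<l+n$, subject to those relations \eqref{eq:recursion} which involve no other $y_j$. The direct limit of these rings over $l$ is $R_n$. In the $l$-th ring, the recursion merely expresses the $y_j$ with $j<l$ through $y_l,\dots,y_{l+n-1}$, and these expressions automatically commute with $B\times C$. So the shift $\phi^{-l}$ identifies this ring with $S_n$. The transition maps then become $\theta$.
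\end{proof}

\begin{proposition}\label{prop:fp}
The groups $A$ and $G_n$ are finitely presented.
\end{proposition}
\begin{proof}
Let $S$ be $R_0$ or $S_n$. The group $H$ is tame and $B\times C$ is generated by finitely many $D$-orbits, so $S$ is $D$-finitely presented. Let $\Gamma$ be the free product of the forty root subgroups $e_{i,i+1}(\cO)$ of the five factors of $H$ and of a finitely generated free group with trivial $D$-action. This group is tame.

Define $\delta\colon\Gamma\to\St_4(S)$ as follows. An element $h$ of one of the root subgroups goes to the image of $\diag(h,h^{-1},1,1)\in\E_4(R_0)=\St_4(R_0)$; here we use \eqref{eq:K2R0}. The free generators go to the elements $x_{ij}(1)$ and, if $S=S_n$, also to the elements $x_{12}(y_i)$. The subring of $M_4(S)$ generated by the corresponding matrices contains the matrix units, and their entries generate $S$. So this subring is $M_4(S)$. By Proposition~\ref{prop:St-fp}, the group $\St_{16}(S)\rtimes D$ is finitely presented.

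For $S=R_0$ it follows that $A=(\St_{16}(R_0)\rtimes D)\rtimes\langle\phi\rangle$ is finitely presented. For $S=S_n$, the map $\theta$ and the identity of $D$ induce an endomorphism $\theta_*$ of $\Lambda_n=\St_{16}(S_n)\rtimes D$. By Lemma~\ref{lem:limit}, the group $\St_{16}(R_n)\rtimes D$ is the direct limit of $\Lambda_n$ along $\theta_*$, and $\phi^{-1}$ acts on it as the automorphism induced by $\theta_*$. Therefore $G_n$ is the mapping torus
\[
\langle\Lambda_n,\phi\mid\phi^{-1}g\phi=\theta_*(g)\text{ for }g\in\Lambda_n\rangle.
\]
It suffices to let $g$ run through a finite generating set.
\end{proof}

\section{Finite quotients}\label{sec:finite}

\subsection{The profinite completions}
For $j\in\Z$ and $l\geq0$ put
\[
\eta_{j,l}=\epsilon_{1,j}\,\epsilon_{1,j+n}\cdots\epsilon_{1,j+ln}.
\]
Iterating \eqref{eq:recursion}, we find
\begin{equation}\label{eq:iterate}
y_j\equiv\sum_{r=0}^{l}\beta_j\beta_{j+n}\cdots\beta_{j+(r-1)n}\,\alpha_{j+rn}\pmod{\eta_{j,l}R_n}.
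\end{equation}

\begin{lemma}\label{lem:stop}
For every homomorphism $\pi$ from $k[B]$ to a finite ring there is an $l$ such that $\pi(\eta_{j,l})=0$ for all $j\in\Z$.
\end{lemma}
\begin{proof}
We work in the first factor of $B$. There is a non-zero $a\in\cO$ with $\pi(e_{12}(a))=1$. Taking commutators with $e_{29}(\cO)$ gives $\pi(e_{19}(a\cO))=1$. Since $1+t$ is a unit, $a\cO$ contains a polynomial $f=\sum_{r\in J}t^r\in\F_2[t]$ with $f(1)=1$, that is, with $|J|$ odd. As $2n$ is a power of $2$, we have
\[
\sum_{r\in J}t^{2(j+rn)}=t^{2j}f^{2n}\in a\cO.
\]
So $z=\prod_{r\in J}z_{1,j+rn}$ satisfies $\pi(z)=1$. On the other hand, $z\eta_{j,l}=-\eta_{j,l}$ for $l=\deg f$. Hence $\pi(\eta_{j,l})=0$.
\end{proof}

\begin{proposition}\label{prop:extend}
Every homomorphism $\pi$ from $R_0$ to a finite ring extends uniquely to $R_n$, and the extension has the same image as $\pi$.
\end{proposition}
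\begin{proof}
By Lemma~\ref{lem:stop}, the series $\sum_{r\geq0}\pi(\beta_j\cdots\beta_{j+(r-1)n}\alpha_{j+rn})$ has only finitely many non-zero terms. By \eqref{eq:iterate}, an extension must send $y_j$ to its sum. Conversely, these sums satisfy the relations \eqref{eq:recursion}.
\end{proof}

For a non-zero ideal $\fa$ of $\cO$ let $H_\fa=\UT_9(\cO/\fa)^5$. The $Q$-equivariant maps $R_0\to k[H_\fa]$ separate the points of $R_0$. They extend to $R_n$, so $R_0$ is a subring of $R_n$.

\begin{corollary}\label{cor:completion}
The natural map $A\to G_n$ induces an isomorphism $\widehat{A}\to\widehat{G_n}$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:extend}, $R_0$ maps onto every finite quotient ring of $R_n$. By Lemma~\ref{lem:level}, $A$ therefore maps onto every finite quotient of $G_n$. This gives surjectivity.

By the same lemma, a homomorphism from $A$ to a finite group factors through $\St_{16}(R_0/J)\rtimes Q$ for a $Q$-invariant ideal $J$ of finite index. The extension $R_n\to R_0/J$ of the quotient map is unique, and hence $Q$-equivariant. So the homomorphism extends to $G_n$. This gives injectivity.
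\end{proof}

\subsection{Residual finiteness of the rings}
We show that, on a suitable direct factor of $R_n$, the elements $y_0,\dots,y_{n-1}$ take values in $R_0$ which can be prescribed rather freely. First we check that such values detect every element of $T$. This uses linearization, as in the theory of generalized polynomial identities.

For $0\leq i<n$ let $P_i\leq P$ be generated by the $g_{i+rn}$ and $h_{i+rn}$ with $r\geq0$. It centralizes $C$. So any choice of elements $u_i\in k[P_i]$ defines a substitution homomorphism $T\to k[P]$, $f\mapsto f(u_0,\dots,u_{n-1})$.

\begin{lemma}\label{lem:generic}
For every non-zero $f\in T$ there are $u_i\in k[P_i]$ with $f(u_0,\dots,u_{n-1})\neq0$.
\end{lemma}
\begin{proof}
Let $d$ be the largest degree of a monomial \eqref{eq:monomial} occurring in $f$. We may assume $d\geq1$. Let $(m_1,\dots,m_d)$ be the sequence of indices of one such monomial. For $1\leq r\leq d$ take
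\[
v_r=e_{15}(a_r)e_{59}(b_r)\in P_{m_r},\qquad a_r,b_r\in t^{m_r}\F_2[t^n].
\]
For $J\subseteq\{1,\dots,d\}$ let $u_i^J$ be the sum of the $v_r$ with $r\in J$ and $m_r=i$. In the alternating sum over $J$, only terms involving every $v_r$ survive. Thus
\begin{equation}\label{eq:linearize}
\sum_J(-1)^{d-|J|}f(u^J_0,\dots,u^J_{n-1})=\sum_{(\mu,\sigma)}c_\mu\cdot{}^{p_1}v_{\sigma(1)}\cdots{}^{p_d}v_{\sigma(d)}\cdot p.
\end{equation}
Here $\mu$ runs through the monomials \eqref{eq:monomial} of degree $d$ whose coefficient $c_\mu$ in $f$ is non-zero, and $\sigma$ through the permutations with $m_{\sigma(r)}=i_r$ for all $r$. There is at least one such pair.

Each product on the right defines a polynomial map $\cO^{2d}\to P$ in the variables $a_r,b_r$. We claim that this map determines $(\mu,\sigma)$. Its value at $0$ is $p$. If only $a_r$ and $b_r$ are allowed to be non-zero, we recover the action of $p_{\sigma^{-1}(r)}$ on $e_{15}(\cO)$ and $e_{59}(\cO)$ by conjugation, and hence the representative $p_{\sigma^{-1}(r)}$ itself. Next, for $q,q'\in P$ the matrices
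\[
{}^qe_{15}(1)=1+E_{15}q^{-1}\qquad\text{and}\qquad{}^{q'}e_{59}(1)=1+q'E_{59}
\]
never commute, since $E_{15}q^{-1}q'E_{59}=E_{19}$ while $E_{59}E_{15}=0$. So for $r\neq r'$, the value at $a_r=b_{r'}=1$, with all other variables zero, shows which of $v_r$ and $v_{r'}$ comes first. This determines $\sigma$, and then $\mu$.

A non-zero polynomial over the domain $\cO$ does not vanish identically on a product of infinite subsets. We can therefore choose $a_r,b_r\in t^{m_r}\F_2[t^n]$ so that the products in \eqref{eq:linearize} are pairwise distinct elements of $P$. Then the right hand side is non-zero, and so is some term on the left.
\end{proof}

Let $Z_+$ be the group generated by all $z_{s,j}$ with $j\geq0$. We call a subgroup $B'\leq B$ \emph{admissible} if it is finite and $B'\cap Z_+=1$.

\begin{proposition}\label{prop:essential}
\leavevmode
\begin{enumerate}
\item Every element of $R_n$ has the form $\phi^l\iota(f)$, where $l\geq0$ and $f\in k[B']\otimes T$ for an admissible $B'$.
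\item Let $B'$ be admissible and $0\neq f\in k[B']\otimes T$. Then there is an $\epsilon\in k[Z_+]$ such that $\epsilon\,\iota(f)$ is a non-zero element of $R_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma~\ref{lem:limit} it suffices to treat $\iota(f)$, where $f\in k[B'']\otimes T$ for a finite subgroup $B''\leq B$. Let $Z_l$ be generated by the $z_{s,j}$ with $0\leq j<l$, and choose $l$ with $B''\cap Z_+\leq Z_l$. Then $B''Z_l\cap Z_+=Z_l$ meets $\phi^l(Z_+)$ trivially, so $B'=\phi^{-l}(B''Z_l)$ is admissible. We have $\iota(f)=\phi^l\iota(\theta^lf)$ and $\theta^lf\in k[B']\otimes T$.

(2) Write $f=\sum_{b\in B'}b\otimes f_b$ and pick $b_0$ with $f_{b_0}\neq0$. By Lemma~\ref{lem:generic} there are $u_i\in k[P_i]$ and a non-zero ideal $\fa$ such that $f_{b_0}(u_0,\dots,u_{n-1})$ has non-zero image in $k[\UT_9(\cO/\fa)]$. We denote images in this ring by a bar. Choose $m\geq1$ with $t^m\equiv1\pmod{\fa}$.

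For finite words $w$ over the alphabet $\{0,1\}^4$ and $j\in\Z$, define $v_j(w)\in k[P]$ by
\[
v_j(\emptyset)=0,\qquad v_j(cw)=c_2+c_1\,g_j^{c_3}h_j^{c_4}\,v_{j+n}(w)\quad\text{for }c=(c_1,c_2,c_3,c_4).
\]
A \emph{program} is a word $w=w_0\cdots w_l$ whose last letter has first coordinate $0$. For $0\leq i<n$ let $\epsilon(i,w)$ be the product, over $0\leq r\leq l$ and $1\leq s\leq4$, of $\epsilon_{s,i+rn}$ or $1-\epsilon_{s,i+rn}$, according as the $s$-th coordinate of $w_r$ is $1$ or $0$. For every program $w$, the recursion \eqref{eq:recursion} gives
\[
\epsilon(i,w)\,y_i=\epsilon(i,w)\,v_i(w).
\]

Fix $i$, and let $V$ be the set of all $\overline{v_i(w)}$, where $w$ is a program. It contains $0$. Note that $\overline{v_j(w)}$ depends on $j$ only modulo $m$. Prefix a program by $m$ letters, all but one of which are $(1,0,0,0)$. Taking the remaining letter to be $(1,1,0,0)$, $(1,0,1,0)$ or $(1,0,0,1)$, we see that $V$ is stable under $v\mapsto1+v$ and under left multiplication by each $\overline{g_{i+rn}}$ and $\overline{h_{i+rn}}$. So $V$ is stable under left multiplication by the finite group $\overline{P_i}$, and hence under $v\mapsto p(1+p^{-1}v)=p+v$ for $p\in\overline{P_i}$. As $k$ is a prime field, $V$ contains $k[\overline{P_i}]$.

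Choose programs $w^{(i)}$ with $\overline{v_i(w^{(i)})}=\overline{u_i}$, and put $\epsilon=\prod_i\epsilon(i,w^{(i)})$. Different $i$ involve different basis elements $z_{s,j}$, so $\epsilon$ is a non-zero central idempotent. We obtain
\[
\epsilon\,\iota(f)=\sum_{b\in B'}\epsilon b\otimes f_b\bigl(v_0(w^{(0)}),\dots,v_{n-1}(w^{(n-1)})\bigr)\in k[B]\otimes k[P]=R_0.
\]
The elements $\epsilon b$ are supported on distinct cosets of $Z_+$, so they are linearly independent. The term belonging to $b_0$ is non-zero, and hence so is the sum.
\end{proof}

\begin{corollary}\label{cor:ring-rf}
The $Q$-equivariant maps $R_n\to k[H_\fa]$ separate the points of $R_n$. The map $\iota$ is injective on $k[B']\otimes T$ for every admissible $B'$. In particular, $k[y_0]\subseteq R_n$ is a polynomial ring.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:essential}, every non-zero element of $R_n$ has a non-zero multiple in $R_0$, and this multiple survives in some $k[H_\fa]$. The remaining assertions follow from part (2) of that proposition.
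\end{proof}

\section{The vanishing of $K_2$}\label{sec:K2}

Corollary~\ref{cor:ring-rf} controls the elementary group over $R_n$, whereas Proposition~\ref{prop:fp} concerns the Steinberg group. In this section we show that the two coincide. We use the following special case of \cite[Theorems 3 and 4]{Wal}.

\begin{theorem}[Waldhausen]\label{thm:waldhausen}
Let $S$ be a semisimple ring and let $V$ be an $S$-bimodule which is free of finite rank on each side. Then the inclusion of $S$ into the tensor algebra of $V$ over $S$ induces an isomorphism on $K_2$.
\end{theorem}

\begin{lemma}\label{lem:stabilize}
Let $B'\leq B$ be finite and let $\kappa\in K_2(16,k[B']\otimes T)$. There is an $m_0$ such that, for every $m\geq m_0$ and every homomorphism $k[B']\to M_m(k)$, the image of $\kappa$ in $K_2(16,M_m(T))$ is trivial.
\end{lemma}
\begin{proof}
The ring $T$ is the directed union of the rings $k\langle Y'\rangle\rtimes P'$, where $P'\leq P$ is finite and $Y'\subseteq Y$ is finite and $P'$-invariant. Such a ring is the tensor algebra over $k[P']$ of its part of degree one, which is free on $Y'$ on each side. Since $K_2(k[P'])=1$, Theorem~\ref{thm:waldhausen} gives $K_2(T)=1$.

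For a simple $k[B']$-module $V$, let $\kappa_V$ be the image of $\kappa$ in
\[
K_2(16,\End_k(V)\otimes T)\cong K_2(16\dim V,T).
\]
There are finitely many such $V$, and $K_2(T)=1$. So there is an $m_0$ such that each $\kappa_V$ is killed by stabilization to $\St_{16m}(T)$ for all $m\geq m_0$.

A homomorphism $k[B']\to M_m(k)$ decomposes $k^m$ into simple modules $V_1,\dots,V_r$, and so it factors through $\prod_i\End_k(V_i)$. By Corollary~\ref{cor:morita}, the image of $\kappa$ is the product of the images of the $\kappa_{V_i}$ under the maps induced by the non-unital corner inclusions $\End_k(V_i)\otimes T\to M_m(T)$. In a basis adapted to the decomposition, each of these maps is a stabilization map $\St_{16\dim V_i}(T)\to\St_{16m}(T)$, up to a renumbering of the indices. Hence every factor is trivial.
\end{proof}

\begin{proposition}\label{prop:K2}
We have $K_2(16,R_n)=1$.
\end{proposition}
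\begin{proof}
By Lemma~\ref{lem:limit} it suffices to show that every $\kappa\in K_2(16,k[B']\otimes T)$, with $B'\leq B$ finite, has trivial image under $\iota$. Let $m_0$ be as in Lemma~\ref{lem:stabilize}. Consider the central idempotents
\[
e_l=1-\prod_{i=0}^{n-1}(1-\eta_{i,l})\in k[B],
\]
which satisfy $e_le_{l+1}=e_{l+1}$. Choose finite groups $B'\leq B_0\leq B_1\leq\cdots$ with union $B$ and with $e_l\in k[B_l]$.

We claim that for some $l$, every simple factor $M_m(k)$ of $e_lk[B_l]$ has $m\geq m_0$. Otherwise, for each $l$, the finite set of representations $B_l\to\GL_m(k)$ with $1\leq m<m_0$ which send $e_l$ to $1$ is non-empty. These sets form an inverse system under restriction. An element of the inverse limit is a homomorphism $k[B]\to M_m(k)$ which sends every $e_l$ to $1$. This contradicts Lemma~\ref{lem:stop}.

Fix such an $l$ and write $R_n=e_lR_n\times(1-e_l)R_n$. The map from $k[B']\otimes T$ to the first factor passes through $e_lk[B_l]\otimes T$. There $\kappa$ becomes trivial by Lemma~\ref{lem:stabilize} and Corollary~\ref{cor:morita}. By \eqref{eq:iterate} we have $(1-e_l)y_i\in R_0$ for $0\leq i<n$. So the map to the second factor passes through the direct factor $(1-e_l)R_0$ of $R_0$, where $\kappa$ becomes trivial by \eqref{eq:K2R0}. One more application of Corollary~\ref{cor:morita} completes the proof.
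\end{proof}

\begin{corollary}\label{cor:rf}
We have $A=\E_{16}(R_0)\rtimes Q\leq\E_{16}(R_n)\rtimes Q=G_n$, and these groups are residually finite.
\end{corollary}
\begin{proof}
The equalities are \eqref{eq:K2R0} and Proposition~\ref{prop:K2}. By Corollary~\ref{cor:ring-rf}, $G_n$ embeds in the product of the groups $\E_{16}(k[H_\fa])\rtimes Q$. These are finitely generated and virtually abelian, hence residually finite.
\end{proof}

\section{Infinitely many groups up to isomorphism}\label{sec:infinitely}

We distinguish the groups $G_n$ by their actions on the direct factors of their commutator subgroups $L_n=\E_{16}(R_n)$. Let $Z=e_{19}(\cO)^5$ be the centre of $H$ and let $X=\Hom(Z,\{\pm1\})$. Then $k[Z]$ is the ring of locally constant $k$-valued functions on the compact space $X$, and its idempotents correspond to the clopen subsets of $X$.

\begin{lemma}\label{lem:factors}
The centre of $R_n$ is $k[Z]$. The direct factors of $L_n$ are exactly the subgroups $\E_{16}(\epsilon R_n)$, where $\epsilon\in k[Z]$ is an idempotent.
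\end{lemma}
\begin{proof}
Clearly $k[Z]$ is central. Up to a power of $\phi$, any central element has the form $\iota(f)$ with $f\in k[B']\otimes T$ and $B'$ admissible. By Corollary~\ref{cor:ring-rf}, $f$ commutes with $T$. Since $Y$ is infinite, some letter $y\in Y$ does not occur in $f$. Every monomial of $yf$ begins with $y$, whereas a monomial of positive degree in $f$ would contribute to $fy$ a monomial which does not. Hence $f\in R_0$. A central element of $k[H]$ is supported on finite conjugacy classes. A matrix in $P$ with finite conjugacy class commutes with a non-trivial element of each $e_{ij}(\cO)$, $i<j$. As $\cO$ is a domain, it commutes with each $E_{ij}$, $i<j$, and so it is central. Thus $f\in k[Z]$.

Central idempotents clearly give direct factors. Conversely, let $L_n=L'\times L''$. Both factors are perfect, since $L_n$ is. By Corollary~\ref{cor:ring-rf}, the surjections $\pi\colon R_n\to M_d(k)$, $d\geq1$, separate the points of $R_n$. For each of them, $\pi(L')$ and $\pi(L'')$ are commuting perfect normal subgroups which generate the quasisimple group $\SL_{16d}(k)$. So exactly one of them is trivial. Let $\epsilon$ be the $(1,2)$-entry of the $L'$-component of $e_{12}(1)$. Then $\pi(\epsilon)=1$ if $\pi(L'')$ is trivial, and $\pi(\epsilon)=0$ otherwise. It follows that $\epsilon$ is a central idempotent and that the $L'$-component of $e_{ij}(a)$ is $e_{ij}(\epsilon a)$ for all $a\in R_n$. Hence $L'=\E_{16}(\epsilon R_n)$.
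\end{proof}

A point $\xi\in X$ gives a homomorphism $k[Z]\to k$. Put $R_{n,\xi}=R_n\otimes_{k[Z]}k$, and define $R_{0,\xi}$ in the same way. Then $\E_{16}(R_{n,\xi})$ is the quotient of $L_n$ by the union of the direct factors $\E_{16}(\epsilon R_n)$ with $\xi(\epsilon)=0$. Let $X_n$ be the set of those $\xi$ for which this quotient is not locally finite. For $j\in\Z$ put
\[
X_{n,j}=\{\xi\in X\mid\xi(\epsilon_{1,j+ln})=1\text{ for all }l\geq0\}.
\]

\begin{lemma}\label{lem:bad}
We have $X_n=\bigcup_{j\in\Z}X_{n,j}$.
\end{lemma}
\begin{proof}
If $\xi$ lies in no $X_{n,j}$, then $R_0\to R_{n,\xi}$ is onto by \eqref{eq:iterate}. So $\E_{16}(R_{n,\xi})$ is locally finite.

Suppose that $\xi$ lies in some $X_{n,j}$. The ring $R_{0,\xi}$ is non-zero, because $R_0$ is free over $k[Z]$. We solve \eqref{eq:recursion} in the polynomial ring $R_{0,\xi}[y]$, one residue class modulo $n$ at a time. If the class contains an index $j$ with $\xi\in X_{n,j}$, then all $\beta_{j+ln}$ with $l\geq0$ are invertible in $R_{0,\xi}$. We set $y_j=y$ and run the recursion in both directions. In every other class we use the series from the proof of Proposition~\ref{prop:extend}, which terminates in $R_{0,\xi}$. All these values commute with $B\times C$. We obtain a homomorphism $R_{n,\xi}\to R_{0,\xi}[y]$ with $y$ in its image. So $R_{n,\xi}$ contains a polynomial ring over $k$, and $\xi\in X_n$.
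\end{proof}

\begin{proposition}\label{prop:distinct}
The groups $G_1,G_2,G_4,G_8,\dots$ are pairwise non-isomorphic.
\end{proposition}
\begin{proof}
Let $\tau_n$ be the supremum of the entropies of those $\phi$-invariant Borel probability measures $\mu$ on $X$ which satisfy $\mu(X_n)=1$. An isomorphism $G_n\to G_{n'}$ maps $L_n$ onto $L_{n'}$. By Lemma~\ref{lem:factors} and Stone duality it induces a homeomorphism of $X$, which maps $X_n$ onto $X_{n'}$. Both groups act on the set of direct factors, and hence on $X$, through the infinite cyclic group generated by $\phi$. So this homeomorphism conjugates $\phi$ to $\phi^{\pm1}$, and $\tau_n=\tau_{n'}$.

It remains to compute $\tau_n$. The group $Z$ is the increasing union of the $\phi$-invariant subgroups $Z^{(m)}=e_{19}((1+t)^{-m}\F_2[t^{\pm1}])^5$, each of which contains $Z^{(0)}$ with finite index. Since $\phi$ acts as multiplication by $t^2$, the dual $X^{(0)}$ of $Z^{(0)}$ is the full shift over the alphabet $\{\pm1\}^{10}$. So $X$ is an inverse limit of finite-to-one extensions of $X^{(0)}$. Consequently, each invariant measure on $X$ has the same entropy as its image on $X^{(0)}$. Every invariant probability measure on $X^{(0)}$ arises as such an image.

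Let $\mu$ be invariant. The sets $X_{n,j}\subseteq X_{n,j+n}$ are translates of each other, so they agree up to a null set. By Lemma~\ref{lem:bad}, $\mu(X_n)=1$ holds if and only if the image of $\mu$ is carried by the subshift
\[
\{\xi\in X^{(0)}\mid\xi(z_{1,j})=-1\text{ for all }j\text{ in some residue class modulo }n\}.
\]
This subshift has between $2^{(10n-1)l}$ and $n2^{(10n-1)l}$ words of length $ln$. By the variational principle, $\tau_n=(10-1/n)\log2$. This number determines $n$.
\end{proof}

We can now assemble the explicit form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:precise}
Let $n$ run through the powers of $2$. The groups $A=\E_{16}(R_0)\rtimes\Z^{13}$ and $G_n=\E_{16}(R_n)\rtimes\Z^{13}$ have the following properties.
\begin{enumerate}
\item They are finitely presented and residually finite.
\item The inclusion $A\to G_n$ induces an isomorphism $\widehat{A}\to\widehat{G_n}$.
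\item The group $\E_{16}(R_0)$ is locally finite, while $G_n$ contains $\SL_{16}(\F_{17}[y])$.
\item The groups $G_n$ are pairwise non-isomorphic.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition~\ref{prop:fp} together with Corollary~\ref{cor:rf}. Part (2) is Corollary~\ref{cor:completion}, and part (4) is Proposition~\ref{prop:distinct}. For (3), note that every finitely generated subring of $R_0$ is finite, because $k$ is finite and $H$ is locally finite. By Corollary~\ref{cor:ring-rf}, $R_n$ contains the polynomial ring $k[y_0]$. So $G_n$ contains $\E_{16}(k[y_0])=\SL_{16}(k[y_0])$.
\end{proof}

\end{document}
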